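\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\M}{\mathfrak M}
\newcommand{\Hmod}{\mathsf H}
\newcommand{\D}{\mathsf D}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\SD}{\operatorname{SD}}
\newcommand{\ev}{\operatorname{ev}}

\title{Splitting of Verlinde Bundles over Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

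\begin{document}

\begin{abstract}
We prove G\"ottsche's splitting conjecture for the projective plane.  Over
the linear system of plane curves of any degree, the bundle of second-order
theta functions is a direct sum of line bundles, and its splitting type is
given by $K$-theoretic Donaldson invariants.  The bundle also splits over
every very ample linear system of positive genus on a del Pezzo surface of
degree at least two.  We assemble the sections of Donaldson line bundles into
a graded module, prove that it is free by a vanishing theorem for weak Fano
varieties, and compute its fibre at a smooth curve.  For plane curves of
degree at least six, we show that splitting fails at all large levels.
\end{abstract}

\maketitle

\section{Introduction}

Beauville identified the second-order theta functions of a curve with the
dual of the space of sections of the determinant line bundle on the moduli
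space of rank-two bundles \cite{Beauville}.  Beauville--Narasimhan--Ramanan
extended this to every rank \cite{BNR}, and Belkale and Marian--Oprea proved
the general strange duality on curves \cite{Belkale,MarianOprea}.  Le Potier
proposed a counterpart on surfaces \cite{LePotierSD}.  For rank-two sheaves
on $\Pp^2$ paired with sheaves on curves of degree $d$, Danila verified it
for $d\le3$ and small second Chern class \cite{Danila}.  Abe treated every
second Chern class for $d\le2$ \cite{Abe}, and G\"ottsche--Yuan did so for
$d\le3$ \cite{GoettscheYuan}.

The Euler characteristics on the rank-two side are the $K$-theoretic
Donaldson invariants.  G\"ottsche--Nakajima--Yoshioka determined their
wall-crossing terms \cite{GNY}.  G\"ottsche proved that their generating
series on $\Pp^2$ and its blow-ups are rational, and computed the plane
series for $d\le11$ \cite{Goettsche}.  In each of these degrees the numerator
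has nonnegative coefficients, whose sum is $2^g$ for $g$ the genus of the
curves.

On the one-dimensional side, the moduli space maps to the linear system with
Jacobians as general fibres \cite{LePotier}.  Maulik--Shen and Yuan showed
that this map is equidimensional on del Pezzo surfaces
\cite{MaulikShen,YuanNonreduced}.  We call the direct image of the $r$-th
power of the theta line bundle the Verlinde bundle of level $r$.  On $\Pp^2$
and two Hirzebruch surfaces, Yuan studied it at level one, and at all levels
in genus at most two \cite{Yuan}.  G\"ottsche conjectured that the Verlinde
bundle of level two is a direct sum of line bundles whose multiplicities are
the coefficients of his numerator \cite[Conjecture~3.3]{Goettsche}.  Part~(1)
of that conjecture concerns sufficiently ample systems on rational surfaces,
and part~(2) concerns plane curves of every degree.  To our knowledge it has
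remained open beyond low genus.

By Horrocks' criterion, splitting amounts to the vanishing of intermediate
cohomology for every twist.  The Donaldson invariants record only Euler
characteristics, and Kodaira vanishing covers only sufficiently positive
twists.  The present paper instead constructs a free graded module from the
rank-two side and compares it with the Verlinde bundle over curves with at
most one node.  This determines the bundle over the reducible and nonreduced
curves as well.

We work over $\C$ with a surface $S$ and a line bundle $\Lambda$ of one of
the following types:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=9mm]
\item $S$ is a del Pezzo surface of degree at least two and
$\Lambda=\Ocal_S$;
\item $S=\Pp^2$ and $\Lambda=\Ocal(1)$.
\end{enumerate}
Put $K=K_S$.  Degrees and stability are taken with respect to $-K$.  Fix a
very ample line bundle $L$ with $L\cdot\Lambda$ even, whose curves have genus
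$g\ge1$.  Put $W=H^0(S,L)$ and $B=|L|$.  Let $N$ be the moduli space of
semistable one-dimensional sheaves $F$ with $c_1(F)=L$ and
$\chi(F)=-L\cdot\Lambda/2$, and let $\pi:N\to B$ be the support map.  Write
$\Theta_\Lambda$ for the line bundle on $N$ with fibre
$\det R\Gamma(F\oplus(F\otimes\Lambda))^{-1}$, and put
$\Theta_\Lambda(j)=\Theta_\Lambda\otimes\pi^*\Ocal_B(j)$.  In type~(a),
$\Theta_\Lambda=\Theta^2$, where $\Theta$ is the divisor of sheaves with a
nonzero section.

Let $\M_j$ be the stack of slope-semistable torsion-free sheaves $E$ of rank
two with $c_2(E)=j$, equipped with an isomorphism $\det E\cong\Lambda$.  Let
$\mu(L)$ be its Donaldson line bundle, let $\partial_j$ be the divisor of
sheaves which are not locally free, and put $V_j=H^0(\M_j,\mu(L))$.

\begin{theorem}[Splitting at level two]\label{thm:intro-splitting}
Put $a_j=h^0(\M_j,\mu(L)(-\partial_j))$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=9mm]
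\item One has $R^i\pi_*\Theta_\Lambda=0$ for $i>0$, and
\[
 \pi_*\Theta_\Lambda\cong\bigoplus_{j\ge0}\Ocal_B(-j)^{\oplus a_j},
 \qquad \sum_ja_j=2^g.
\]
\item The strange duality map $V_j^\vee\to H^0(N,\Theta_\Lambda(j))$ is an
isomorphism for every $j$.  Consequently,
\begin{equation}\label{eq:hilbert-series}
 \sum_j\dim V_j\,t^j=\frac{\sum_ja_jt^j}{(1-t)^{\chi(L)}}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Combine Lemma~\ref{lem:one-dimensional} with Theorems~\ref{thm:free}
and~\ref{thm:splitting}.
\end{proof}

Corollary~\ref{cor:donaldson} identifies the left side of
\eqref{eq:hilbert-series} with the Donaldson series up to finitely many
terms.  On the plane the identification is exact.  Let $M(c_1,j)$ be the
Gieseker moduli space of rank-two sheaves on $\Pp^2$ with Chern classes $c_1$
and $j$, and let $H$ be the class of a line.  Following \cite{Goettsche},
define a power series $p_d(t)=\sum_jp_{d,j}t^j$ by
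\[
 1+\binom{d+2}2t+\sum_{j\ge2}\chi\bigl(M(0,j),\mu(dH)\bigr)t^j
 =\frac{p_d(t)}{(1-t)^{\binom{d+2}2}}.
\]

\begin{theorem}[G\"ottsche's conjecture for plane curves]
\label{thm:intro-plane}
Let $L=dH$ with $d\ge3$, and put $c=\lfloor d^2/4\rfloor$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=9mm]
\item The series $p_d$ is a polynomial with nonnegative coefficients, and
\[
 \pi_*\Theta^2\cong\bigoplus_j\Ocal_B(-j)^{\oplus p_{d,j}}.
\]
\item If $d$ is odd, then $\pi_*\Theta^2\cong(\pi_*\Theta^2)^\vee(-c)$.  If
$d$ is even, then
\[
 \pi_*\Theta_{\Ocal(1)}\cong(\pi_*\Theta^2)^\vee(-c)
 \cong\bigoplus_j\Ocal_B(j-c)^{\oplus p_{d,j}}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Corollary~\ref{cor:plane-type} and Proposition~\ref{prop:duality}.
\end{proof}

For $d\le2$ one has $N=B$ and $p_d=1$, and the same formulas are immediate.
Thus part~(2) of the conjecture holds in every degree.  For example,
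G\"ottsche's value of $p_5$ gives
\[
 \pi_*\Theta^2\cong\Ocal\oplus\Ocal(-2)^{\oplus21}\oplus\Ocal(-3)^{\oplus20}
 \oplus\Ocal(-4)^{\oplus21}\oplus\Ocal(-6)
\]
on the space $\Pp^{20}$ of quintics.  Theorem~\ref{thm:intro-splitting} proves
the splitting and vanishing assertions of part~(1) in types (a) and~(b).
Other determinants and other rational surfaces are not treated here.

The restriction on the level cannot be dropped.

\begin{theorem}[Failure at large level]\label{thm:intro-large}
Let $S=\Pp^2$ and $L=dH$ with $d\ge6$.  For all sufficiently large $r$, the
sheaf $\pi_*\Theta^r$ is not a direct sum of line bundles.
\end{theorem}

\begin{proof}
This follows from Proposition~\ref{prop:large-level}.
\end{proof}

Several ingredients have earlier forms.  Comparing consecutive second Chern
classes along the sheaves which are not locally free is Abe's method
\cite{Abe}.  Bertram described rank-two theta functions on a curve as
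polynomials on extension spaces \cite{Bertram}.
Marian--Oprea--Pandharipande used Wirtinger duality in families of smooth
curves \cite{MOP}.  The main new steps are the vanishing theorem of
Section~\ref{sec:vanishing} and the fibre calculation of
Section~\ref{sec:fibre}.

Sections~\ref{sec:moduli} and~\ref{sec:module} collect the facts on the two
moduli spaces and make $\bigoplus_jV_j^\vee$ a module over the coordinate
ring of $B$.  Sections~\ref{sec:vanishing} and~\ref{sec:fibre} show that this
module is free of rank at most $2^g$.  Section~\ref{sec:splitting} compares
it with the Verlinde bundle, and Section~\ref{sec:plane} treats plane curves.

\section{Determinant line bundles on the two moduli spaces}
\label{sec:moduli}

For a family $\mathcal P$ of perfect complexes on $S$ and a class $w$ in the
Grothendieck group of $S$, put
$\lambda_{\mathcal P}(w)=\det R\Gamma(S,\mathcal P\otimes w)^{-1}$.  We omit
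the subscript for a universal family.  Since $S$ has a full exceptional
collection, every family is an iterated extension of external products.
Hence two families of classes $p$ and $q$ over the same base satisfy
\begin{equation}\label{eq:kunneth}
 \det R\Gamma(S,\mathcal P\otimes\mathcal Q)^{-1}
 \cong\lambda_{\mathcal P}(q)\otimes\lambda_{\mathcal Q}(p).
\end{equation}
Serre duality gives
$\lambda_{\mathcal P^\vee}(w)\cong\lambda_{\mathcal P}(w^\vee\otimes K)^{-1}$.
Taking $\mathcal Q=\mathcal P^\vee$, we find that the moduli space of
unobstructed stable sheaves of class $p$ has canonical bundle
\begin{equation}\label{eq:canonical}
 \lambda\bigl(p^\vee\otimes([K]-[\Ocal_S])\bigr).
\end{equation}

\subsection{One-dimensional sheaves}

A semistable sheaf $F$ has $\Ext^2(F,F)=\Hom(F,F\otimes K)^\vee=0$.  Thus $N$
is a good quotient of a smooth scheme, and it is normal with rational
singularities \cite{Boutot}.  We use three known facts.  First, $N$ is
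irreducible and every fibre of $\pi$ has dimension $g$
\cite{LePotier,MaulikShen,YuanNonreduced}.  Second,
$\lambda(\Ocal_x)\cong\pi^*\Ocal_B(-1)$ \cite[Proposition~2.8]{LePotier}.
Third, $\Theta_\Lambda$ is $\pi$-ample, because the GIT polarization of $N$
is a positive multiple of it up to a pullback from $B$; see
\cite[Section~3]{Yuan}.

Let $B^\circ\subset B$ be the locus of integral curves which are smooth or
have a single node as their only singularity.

\begin{lemma}\label{lem:one-dimensional}
The complement of $B^\circ$ has codimension at least two.  The sheaf
$\pi_*\Theta_\Lambda$ is torsion-free of rank $2^g$, and
$R^i\pi_*\Theta_\Lambda=0$ for $i>0$.
\end{lemma}

\begin{proof}
A general line in $B$ is a Lefschetz pencil.  Its vanishing cycles are
conjugate up to sign, and they span the first homology of a smooth member
because $b_1(S)=0$.  Since $g\ge1$, they are nonzero.  The singular members
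are therefore irreducible, and the line lies in $B^\circ$.

The direct image is torsion-free because $N$ is integral.  On the Jacobian of
a smooth curve, $\Theta_\Lambda$ is twice a principal polarization, which
gives the rank.  The open set $\pi^{-1}(B^\circ)$ consists of stable sheaves,
and its complement has codimension at least two.  The class in
\eqref{eq:canonical} is here a multiple of $[\Ocal_x]$, so $K_N$ is a line
bundle pulled back from $B$.  Hence $N$ has canonical singularities and
relative Kawamata--Viehweg vanishing applies.
\end{proof}

\subsection{Rank-two sheaves}

Slope semistability gives $\Ext^2(E,E)=0$, so $\M_j$ is smooth of pure
dimension $4j-\Lambda^2-3$.  By the Bogomolov inequality it is empty for
$j<0$ in type~(a) and for $j<1$ in type~(b).  Since the determinant is fixed,
$\lambda(\Ocal_x)$ is trivial.  On classes of rank zero, $\lambda$ therefore
depends only on the first Chern class.  For a line bundle $M$ on $S$, put
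\[
 \mu(M)=\lambda\bigl([\Ocal_S]-[M^{-1}]\bigr).
\]
This is additive in $M$.  If $M\cdot\Lambda$ is even, the automorphism $-1$
acts trivially on $\mu(M)$, which then descends to the usual Donaldson line
bundle on the moduli space of slope-stable sheaves.

\begin{lemma}\label{lem:strata}
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=9mm]
\item The locus in $\M_j$ where $E^{\vee\vee}/E$ has length $l$ and is
supported at $s$ points has codimension at least $2l-s$.
\item In type~\textnormal{(a)}, the sheaves which are not slope-stable form a
locus of codimension at least $j-1$.  In type~\textnormal{(b)} there are no
such sheaves.
\item In type~\textnormal{(a)}, the only sheaf in $\M_0$ is
$\Ocal_S^{\oplus2}$, and every sheaf in $\M_1$ is an extension of the ideal
sheaf $I_x$ of a point by $\Ocal_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double dual lies in $\M_{j-l}$.  The length-$m$ quotients of a rank-two
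bundle supported at a given point form a variety of dimension $2m-1$
\cite{EllingsrudLehn}.  The locus in (i) thus has dimension at most
$\dim\M_j-4l+2l+s$.

In type~(a), consider the extensions
\begin{equation}\label{eq:wall}
 0\longrightarrow I_{Z_1}(\xi)\longrightarrow E
 \longrightarrow I_{Z_2}(-\xi)\longrightarrow0,
\end{equation}
where $\xi$ is orthogonal to an ample class.  The total length of $Z_1$ and
$Z_2$ is $l=j+\xi^2$.  Since $K-2\xi$ is not effective,
$\Ext^2(I_{Z_2}(-\xi),I_{Z_1}(\xi))=0$.  The stack of these extensions, with
fixed determinant, has dimension
\begin{equation}\label{eq:wall-dimension}
 2l+\bigl(l-\chi(\Ocal_S(2\xi))\bigr)-1=3j-2+\xi^2+\xi\cdot K.
\end{equation}
A sheaf in $\M_j$ which is not slope-stable has the form \eqref{eq:wall} with
$\xi\cdot K=0$, and then $\xi^2\le0$.  In type~(b), rank and first Chern
class are coprime.  This proves (ii).

In (iii) one has $\chi(E)=2-j>0$ and $H^2(E)=0$, so $E$ has a section.  By
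semistability the resulting subsheaf $\Ocal_S$ is saturated.  The quotient is
the ideal sheaf of a scheme of length $j$, and $H^1(\Ocal_S)=0$.
\end{proof}

\section{The graded module of rank-two sections}\label{sec:module}

\subsection{Modification at a point}

A nonzero $f\in W$ with zero curve $C$ gives an exact sequence
$0\to E\otimes L^{-1}\to E\to E|_C\to0$, and hence an isomorphism
\[
 \iota_f:\mu(L)_E\xrightarrow{\ \sim\ }\det R\Gamma(C,E|_C)^{-1}.
\]
Let $\mathfrak H_j$ be the stack of inclusions $E\subset E'$, where
$E'\in\M_{j-1}$ is locally free at a point $x$ and $E'/E\cong\Ocal_x$.  It
maps to $\M_j$.  By Lemma~\ref{lem:strata}(i), it is a $\Pp^1$-bundle over an
open substack of $\M_{j-1}\times S$ whose complement has codimension at least
three.  Additivity of determinants gives an isomorphism
\begin{equation}\label{eq:hecke}
 \mu(L)_E\cong\mu(L)_{E'}\otimes L_x
\end{equation}
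of line bundles on $\mathfrak H_j$.  If $f(x)\ne0$, then $E|_C=E'|_C$.  We
fix the sign in \eqref{eq:hecke} so that
\begin{equation}\label{eq:hecke-curve}
 \iota_f(u\otimes f(x))=\iota_f(u)\qquad(u\in\mu(L)_{E'}).
\end{equation}

By \eqref{eq:hecke}, the pullback of a section $s\in V_j$ to $\mathfrak H_j$
descends along the $\Pp^1$-bundle, and it then extends to $\M_{j-1}\times S$.
This defines a linear map
\[
 \delta:V_j\longrightarrow V_{j-1}\otimes W.
\]
The tensor $(\delta\otimes1)\delta s$ is symmetric in its two factors $W$.
It suffices to check this at a locally free sheaf and two distinct points.
The modifications at these points commute, and \eqref{eq:hecke-curve},
applied to an $f$ vanishing at neither point, identifies the two values.
The transpose of $\delta$ therefore makes
\[
 \Hmod=\bigoplus_jV_j^\vee
\]
a graded module over $R=\Sym W^\vee$.  We will see in
Section~\ref{sec:free} that each $V_j$ is finite-dimensional.

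\subsection{The strange duality homomorphism}

For $E\in\M_j$ and $F\in N$, the complex $R\Gamma(E\otimes F)$ has amplitude
$[0,1]$ and Euler characteristic zero.  Its inverse determinant
$\mathcal D_j$ has a canonical section, which vanishes where
$H^0(E\otimes F)\ne0$.  By \eqref{eq:kunneth} there is an isomorphism
\[
 \alpha_j:\mathcal D_j\xrightarrow{\ \sim\ }\mu(L)\boxtimes\Theta_\Lambda(j).
\]
Since $N$ is projective and integral, $\alpha_j$ is determined by its
restriction to one slice $\M_j\times\{F_0\}$, and that restriction may be
prescribed.  Let $F_0$ be a line bundle on a smooth curve $C_0=(f_0=0)$.  A
divisor of $F_0$ and the isomorphism $\det E\cong\Lambda$ identify
$\det R\Gamma(E\otimes F_0)$ with $\det R\Gamma(E|_{C_0})$, up to a constant
line.  We normalize all $\alpha_j$ by this identification, by $\iota_{f_0}$,
and by the trivialization of $\Ocal_B(j)$ at $C_0$ given by $f_0$.  The
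canonical section becomes
\[
 \sigma_j\in V_j\otimes H^0(N,\Theta_\Lambda(j)),
\]
and contraction with $\sigma_j$ is the strange duality map.

\begin{lemma}\label{lem:linear}
Let $\ev\in W\otimes W^\vee$ be the equation of the universal curve.  Then
$(\delta\otimes1)\sigma_j=\sigma_{j-1}\cdot\ev$.  Equivalently, the maps
$V_j^\vee\to H^0(N,\Theta_\Lambda(j))$ form a homomorphism of $R$-modules
\[
 \SD:\Hmod\longrightarrow\bigoplus_jH^0(N,\Theta_\Lambda(j)).
\]
\end{lemma}

\begin{proof}
On $\mathfrak H_j$ there is a triangle
\[
 R\Gamma\bigl((E'/E)\otimes^{\mathbf L}F\bigr)[-1]\longrightarrow
 R\Gamma(E\otimes F)\longrightarrow R\Gamma(E'\otimes F)\longrightarrow.
\]
The canonical section of its first term is the determinant at $x$ of a
presentation of $F$, so it cuts out the universal curve.  We obtain an
isomorphism
$\mathcal D_j\cong\mathcal D_{j-1}\otimes(L\boxtimes\Ocal_B(1))$ which sends
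the canonical section to the canonical section times $\ev$.  Its composite
with $\alpha_{j-1}$ differs from $\alpha_j$ by a unit on
$\mathfrak H_j\times N$.  This unit is constant along $N$.  At $F_0$ and
$x\notin C_0$ it equals one, by \eqref{eq:hecke-curve} and because the
normalization depends only on the restriction to $C_0$.
\end{proof}

\subsection{Sections on the boundary divisor}

We give $\partial_j$ its reduced structure.  Put
$G=L\oplus(K\otimes\Lambda^{-1})$.

\begin{lemma}\label{lem:boundary}
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=9mm]
\item The kernel of $\delta$ on $V_j$ is $H^0(\M_j,\mu(L)(-\partial_j))$.
\item If $H^1(\M_j,\mu(L)(-\partial_j))=0$, then the complex
\begin{equation}\label{eq:koszul}
 V_j\longrightarrow V_{j-1}\otimes W\longrightarrow
 V_{j-2}\otimes{\textstyle\bigwedge^2}W
\end{equation}
is exact at its middle term.
\item One has $\mu(L)(-\partial_j)\cong\lambda(G)$.
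\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak U\subset\M_j$ be the open substack where $E^{\vee\vee}/E$ is
the structure sheaf of at most two distinct points.  Its complement has
codimension at least three by Lemma~\ref{lem:strata}(i).  At a singular point
$x$, such a sheaf is locally $\Ocal\oplus I_x$.  In local coordinates $u,v$,
the versal deformation of this germ is the cokernel of
\begin{equation}\label{eq:local-model}
 (u-t_1,\ v-t_2,\ t_3):\Ocal\longrightarrow\Ocal^{\oplus3},
\end{equation}
which fails to be locally free exactly when $t_3=0$.  We have
$H^2(\mathcal End\,E)=H^2(\mathcal End\,E^{\vee\vee})=0$, so the deformation
space of $E$ is smooth over the product of the local deformation spaces.
Hence $\partial_j\cap\mathfrak U$ is a normal crossing divisor with one
branch for each singular point.  Along a branch the family is locally
$\Ocal\oplus I_{(t_1,t_2)}$.  Taking the double dual near that point lifts
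the branch to $\mathfrak H_j$.  Conversely, the inclusions with $E'$ locally
free are dense in $\mathfrak H_j$ and arise in this way.  This proves (i).

Let $s'\in V_{j-1}\otimes W$ lie in the kernel of the second map of
\eqref{eq:koszul}.  Through \eqref{eq:hecke}, it gives a section of $\mu(L)$
on each branch.  At a sheaf $E$ with singular points $x$ and $y$, the two
branches give the values of $(\delta\otimes1)s'$ at $(E^{\vee\vee},x,y)$ and
$(E^{\vee\vee},y,x)$.  These agree by assumption.  The branches are
transverse, so the sections glue on $\partial_j\cap\mathfrak U$.  The divisor
$\partial_j$ is Cohen--Macaulay, and $\partial_j\setminus\mathfrak U$ has
codimension at least two in it.  The glued section therefore extends to
$\partial_j$.  Under the hypothesis of (ii) it lifts to some $s\in V_j$, and
$\delta s=s'$.

For (iii), let $\mathcal E$ be the universal sheaf.  The exterior product
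gives a morphism $\mathcal E\to R\mathcal Hom(\mathcal E,\Lambda)$, which is
an isomorphism where $\mathcal E$ is locally free.  Near a general point of
$\partial_j$, the model \eqref{eq:local-model} shows that $\mathcal E$ is
reflexive.  The cone there is $\mathcal Ext^1(\mathcal E,\Lambda)[-1]$, a
shifted line bundle on a locus mapping isomorphically to $\partial_j$.
Taking determinants of cohomology and using Serre duality gives
\[
 \Ocal(-\partial_j)\cong\lambda(\Ocal_S)\otimes\lambda(K\otimes\Lambda^{-1}).
\]
Finally, $\mu(L)\cong\lambda([L]-[\Ocal_S])$.
\end{proof}

\section{Vanishing of the first cohomology}\label{sec:vanishing}

The line bundle $\mu(L)(-\partial_j)$ need not be nef or effective.  The
vanishing required by Lemma~\ref{lem:boundary} comes instead from the
divisibility of the canonical class of the moduli space.

\subsection{Weak Fano varieties of index at least two}

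\begin{proposition}\label{prop:fano}
Let $Y$ be a projective variety with canonical singularities, and let $A$ be
a nef and big Cartier divisor with $-K_Y\sim mA$ for an integer $m\ge2$.  Let
$Y^\circ$ be a smooth open subset whose complement has codimension at least
two.  If $m=2$, assume that no complete curve $\Gamma\subset Y^\circ$ with
$A\cdot\Gamma=1$ passes through a general point.  Let $D$ be a Cartier
divisor such that $D+tA$ is nef for $t\gg0$.  Then $H^1(Y,D)=0$.
\end{proposition}

\begin{proof}
Put $n=\dim Y$, and choose the canonical divisor $K_Y=-mA$.  A small
$\Q$-factorialization changes neither the hypotheses nor the cohomology of
$D$, so we may assume that $Y$ is $\Q$-factorial.  It is then a Mori dream
space \cite[Corollary~1.3.2]{BCHM}.  Thus the minimal model program for any
divisor exists and terminates, and the cone of curves of each model is
rational polyhedral \cite{HuKeel}.

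We run the program for $D$ with scaling of $A$, starting from $Y_0=Y$.  Let
$D_i$ and $A_i$ be the transforms on $Y_i$, and let $t_i\ge0$ be least such
that $D_i+t_iA_i$ is nef.  If $t_i<m$, we stop.  Otherwise there is an
extremal ray on which $D_i+t_iA_i$ is zero and $A_i$ is positive.  Both $D_i$
and $K_{Y_i}=-mA_i$ are negative on this ray.  If it defines a fibration, we
stop.  If not, let $Y_{i+1}$ be its divisorial contraction or flip; then
$D_{i+1}+t_iA_{i+1}$ is nef.  Every step is $K$-negative, so every $Y_i$ has
canonical singularities.

Let $T_i\subset Y_i$ be the complement of the open set over which all the
preceding steps are isomorphisms.  It contains no divisor.  We claim that it
has codimension at least three.  Suppose that $T$ is a component of
codimension two.  By \cite[Lemma~3.38]{KM}, each divisor $Q$ over $Y_i$ with
centre $T$ has discrepancy $a(Q,Y_i)>a(Q,Y)\ge0$.  Hence $Y_i$ is terminal,
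and therefore smooth, at the generic point of $T$.  Let $Q$ be the
exceptional divisor of the blow-up of that point, so that $a(Q,Y_i)=1$.  On a
common resolution with maps $p$ to $Y$ and $q$ to $Y_i$,
\[
 a(Q,Y_i)-a(Q,Y)=m\operatorname{ord}_Q(q^*A_i-p^*A).
\]
The left side lies in $(0,1]$.  The right side lies in $m\mathbb Z$, because
$A$ is Cartier and $A_i$ is Cartier at the generic point of $T$.  This
contradiction proves the claim.

On $Y_i$, the sheaf of any Weil divisor is Cohen--Macaulay, and Serre duality
and Kawamata--Viehweg vanishing hold for it
\cite[Corollaries~5.25 and~5.27]{KM}, \cite[Section~1-2]{KMM}.  For a flip,
let $U$ be the common open set.  Its complement has codimension at least two
in $Y_i$ and at least three in $Y_{i+1}$.  Therefore
\[
 H^1(Y_i,D_i)\hookrightarrow H^1(U,D_i)=H^1(Y_{i+1},D_{i+1}).
\]
For a divisorial contraction or a fibration $\psi:Y_i\to Z$, the divisor
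$-D_i$ is $\psi$-ample.  Duality and relative vanishing give
\begin{equation}\label{eq:dual-pushforward}
 H^1(Y_i,D_i)^\vee\cong H^{n-1}\bigl(Z,\psi_*\Ocal(K_{Y_i}-D_i)\bigr).
\end{equation}
In the divisorial case the direct image is a subsheaf of
$\Ocal(K_{Y_{i+1}}-D_{i+1})$, and the quotient is supported in dimension at
most $n-3$.  The two sheaves have the same $H^{n-1}$, so
$H^1(Y_i,D_i)\cong H^1(Y_{i+1},D_{i+1})$.  It remains to prove the vanishing
on the last model.

If $t_i<m$, then $D_i-K_{Y_i}=D_i+mA_i$ is nef, since $D_i+tA_i$ is nef for
$t=t_i$ and for some $t\ge m$.  It is also big, being the sum of the nef
divisor $D_i+t_iA_i$ and the big divisor $(m-t_i)A_i$.  Kawamata--Viehweg
vanishing applies.

Otherwise the program ends with a fibration $\psi:Y_i\to Z$.  If
$\dim Z\le n-2$, the group in \eqref{eq:dual-pushforward} is zero.  If
$\dim Z=n-1$, a general fibre $\Gamma\cong\Pp^1$ avoids any given subset of
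codimension two.  It is therefore a complete curve in $Y^\circ$, and
$2=-K_Y\cdot\Gamma=mA\cdot\Gamma$.  This forces $m=2$ and $A\cdot\Gamma=1$,
which was excluded.
\end{proof}

\subsection{Freeness of the module}\label{sec:free}

Let $\M_j^{\mathrm{ss}}\subset\M_j$ be the open substack of sheaves which are
Gieseker semistable for the twisted Hilbert polynomial
$P_E(n)=\chi(G\otimes E\otimes K^{-n})$.  It contains all slope-stable
sheaves and has a projective good moduli space $M_j$ \cite{MW}.  This is
Simpson's moduli space of the $\mathcal End(G)$-modules $G\otimes E$
\cite[Theorem~4.7]{Simpson}.  For suitable $n'\gg n\gg0$, his construction
polarizes it by a power of
\[
 \lambda(G\otimes K^{-n})^{P_E(n')}\otimes
 \lambda(G\otimes K^{-n'})^{-P_E(n)}.
\]
Now $\lambda(G\otimes K^{-n})\cong\lambda(G)\otimes\mu(-K)^{2n}$.  The
polarization is thus a positive multiple of $\lambda(G)+t\mu(-K)$, where
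$t\to2n$ as $n'\to\infty$.  Hence
\begin{equation}\label{eq:ample}
 \lambda(G)+t\mu(-K)\ \text{is ample on $M_j$ for arbitrarily large $t$.}
\end{equation}
Whenever $\M_j^{\mathrm{ss}}$ is dense in $\M_j$, the projectivity of $M_j$
shows that $V_j$ is finite-dimensional.  By Lemma~\ref{lem:strata}(ii), this
covers all cases except $j\le1$ in type~(a).  Those two spaces are computed
in the proof of Theorem~\ref{thm:free}.

\begin{proposition}\label{prop:vanishing}
Let $j\ge3$ in type~\textnormal{(a)}, or $j\ge2$ in type~\textnormal{(b)}.
Then
\[
 H^1(\M_j,\mu(L)(-\partial_j))=0.
\]
\end{proposition}

\begin{proof}
Put $(A,m)=(\mu(-K),2)$ in type~(a) and $(A,m)=(\mu(2H),3)$ in type~(b).  The
automorphism $-1$ acts trivially on $A$ and on
$\lambda(G)\cong\mu(L)(-\partial_j)$.  The two summands of a strictly
polystable sheaf have the same twisted Hilbert polynomial, and in particular
the same slope.  Its automorphism group therefore also acts trivially on both
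line bundles, so they descend to $M_j$.  By Lemma~\ref{lem:strata}(ii), the
complement of $\M_j^{\mathrm{ss}}$ has codimension at least two.  Thus
\[
 H^1(\M_j,\lambda(G))\hookrightarrow H^1(\M_j^{\mathrm{ss}},\lambda(G))
 =H^1(M_j,\lambda(G)).
\]
We apply Proposition~\ref{prop:fano} to each component $Y$ of $M_j$, with
$D=\lambda(G)$ and with $Y^\circ$ the slope-stable locus.

The variety $Y$ is normal with rational singularities \cite{Boutot}.  In
type~(a), the strictly polystable sheaves form a subset of dimension at most
$2j\le\dim Y-3$.  Together with Lemma~\ref{lem:strata}(ii), this shows that
$Y\setminus Y^\circ$ has codimension at least two.  Formula
\eqref{eq:canonical} gives $K_Y\cong\mu(2K)\cong-mA$.  In particular $K_Y$ is
Cartier, so the singularities are canonical.  By \eqref{eq:ample}, $A$ is nef
and $D+tA$ is nef for $t\gg0$.  Sections of a power of $A$ separate
slope-stable bundles \cite[Section~8.2]{HL}, so $A$ is big.

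In type~(a), suppose that a complete curve $\Gamma\subset Y^\circ$ with
$\mu(-K)\cdot\Gamma=1$ passes through a general point.  Since $\Pic S$ is
unimodular, there is a class $\gamma\in\Pic S$ with
$\mu(M)\cdot\Gamma=M\cdot\gamma$ for every $M$.  The effective cone of $S$ is
generated by finitely many smooth rational curves $\ell$, and they satisfy
$-K\cdot\ell<K^2$.  For a slope-stable bundle $E$, this gives
\[
 H^2(\mathcal End\,E(-\ell))=\Hom(E,E(K+\ell))^\vee=0.
\]
Every deformation of $E|_\ell$ therefore comes from a deformation of $E$, and
a general $E\in Y^\circ$ is trivial on $\ell$.  The canonical section of
$\lambda(\Ocal_\ell(-1))\cong\mu(\ell)$ does not vanish at such a point, so
$\ell\cdot\gamma\ge0$.  Hence $\gamma$ is nef and $-K\cdot\gamma=1$.  By
adjunction $\gamma^2$ is odd, so $\gamma^2\ge1$.  The Hodge index theorem
gives $\gamma^2K^2\le1$, contrary to $K^2\ge2$.
\end{proof}

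\begin{theorem}[Freeness]\label{thm:free}
There is an isomorphism of graded $R$-modules
$\Hmod\cong\bigoplus_jR(-j)^{\oplus a_j}$.
\end{theorem}

\begin{proof}
The degree-$j$ part of $\operatorname{Tor}_1^R(\Hmod,\C)$ is dual to the
middle cohomology of \eqref{eq:koszul}.  The degree-$j$ part of
$\Hmod\otimes_R\C$ is dual to $\ker\delta$, which has dimension $a_j$ by
Lemma~\ref{lem:boundary}(i).  Since $\Hmod$ is bounded below, it suffices to
show that \eqref{eq:koszul} is exact at its middle term for every $j$.  This
is trivial when $\M_{j-1}$ is empty.  Lemma~\ref{lem:boundary}(ii) and
Proposition~\ref{prop:vanishing} then leave only $j=1,2$ in type~(a).

By Lemma~\ref{lem:strata}(iii), $V_0=\C$.  On a smooth curve $(f=0)$, choose
a line bundle $F$ with no cohomology.  By Lemma~\ref{lem:linear}, the
sections $s_j=\sigma_j(\,\cdot\,,F)$ satisfy $\delta s_j=s_{j-1}\otimes f$,
and $s_0\ne0$.  Such equations $f$ span $W$, and their squares span
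$\Sym^2W$.  Hence $V_1\to W$ and $V_2\to\Sym^2W$ are surjective.

It remains to show that $V_1\to W$ is injective.  Scaling the class of an
extension $0\to\Ocal_S\to E\to I_x\to0$ gives a $\C^*$-equivariant family
over $\mathbb A^1$ with central fibre $\Ocal_S\oplus I_x$.  Both summands
have first Chern class zero, so $\C^*$ acts trivially on the central fibre of
$\mu(L)$.  An invariant section which vanishes at the origin thus vanishes on
all of $\mathbb A^1$.  A section in $\ker\delta$ vanishes at every
$\Ocal_S\oplus I_x$, and hence everywhere.
\end{proof}

\section{The fibre over a smooth curve}\label{sec:fibre}

Fix an integral curve $C=(f=0)$ in $B$.

\subsection{Serre extensions and their restrictions}

Let $A$ be an ample line bundle on $S$, and put
$P=A^2\otimes\Lambda\otimes K$.  Then $H^1(P)=0$.  For a finite subscheme
$Z\subset S$, Serre duality gives
\[
 \D(Z):=\Ext^1(I_Z\otimes A\otimes\Lambda,A^{-1})
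 =\{e\in H^0(P|_Z)^\vee: e|_{H^0(S,P)}=0\}.
\]
Write $E_{Z,e}$ for the corresponding extension; its determinant is
$\Lambda$.  If $Z\subset Z'$, then $\D(Z)\subset\D(Z')$, and $E_{Z',e}$ is the
preimage of $I_{Z'}\otimes A\otimes\Lambda$ in $E_{Z,e}$.  If $Z$ is reduced,
write $e=\sum_{z\in Z}e_z$ with $e_z\in P_z^\vee$.  Then $E_{Z,e}$ is locally
free at $z$ exactly when $e_z\ne0$.  Let $\D^\times(Z)$ be the open set on
which every $e_z$ is nonzero.

If $Z$ is disjoint from $C$, restriction of extensions defines
\[
 \rho:\D(Z)\longrightarrow H^1(C,A^{-2}\otimes\Lambda^{-1})
 =\bigl(H^0(P\otimes L)/fH^0(P)\bigr)^\vee.
\]
This map is dual to the connecting homomorphism of
\[
 0\longrightarrow I_Z\otimes P\xrightarrow{\ f\ }I_Z\otimes P\otimes L
 \longrightarrow(P\otimes L)|_C\longrightarrow0.
\]
With the appropriate sign convention, it is therefore given by
\begin{equation}\label{eq:rho}
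 \rho(e)(\phi)=e(\phi/f),\qquad\phi\in H^0(P\otimes L).
\end{equation}

Call a finite set $Z\subset S\setminus C$ \emph{large} if it lies on no curve
of degree at most $\deg(A\otimes\Lambda)$, and no nonzero section of
$P\otimes L$ vanishes at all but one of its points.  Every finite subset of
$S\setminus C$ is contained in a large one.

\begin{lemma}\label{lem:extension}
Let $Z$ be large.  Then $E_{Z,e}$ is a slope-stable bundle for every
$e\in\D^\times(Z)$, and the restriction of $\rho$ to $\D^\times(Z)$ is smooth
and surjective.  Consequently every rank-two bundle on $C$ with determinant
$\Lambda|_C$ is the restriction of a bundle in some $\M_j$.
\end{lemma}

\begin{proof}
A line subsheaf of nonnegative degree cannot map nontrivially to $A^{-1}$.
It would thus map nontrivially to $I_Z\otimes A\otimes\Lambda$ and give a
curve of degree at most $\deg(A\otimes\Lambda)$ through $Z$.  This proves
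stability.

The formula in \eqref{eq:rho} defines a map
$H^0(P|_Z)^\vee\to H^0(P\otimes L)^\vee$.  For each $z\in Z$, it is already
surjective on the subspace $e_z=0$.  Hence $\rho$ is surjective and no
coordinate $e_z$ is constant on its fibres.  Every fibre therefore meets
$\D^\times(Z)$.

Finally, if $E_C$ is a rank-two bundle on $C$ and $A$ is sufficiently ample,
then $E_C\otimes A$ has a nowhere vanishing section.  This presents $E_C$ as
an extension whose class lies in the target of $\rho$.
\end{proof}

\subsection{Descent to the curve}

Suppose now that $C$ is smooth.  Let $\C_f$ be the residue field of $R$ at
the point $f\in W$.  The dual of $\Hmod\otimes_R\C_f$ is the space of
sequences $s=(s_j)\in\prod_jV_j$ such that
\begin{equation}\label{eq:eigen}
 \delta s_j=s_{j-1}\otimes f\qquad\text{for every }j.
\end{equation}
Fix such a sequence.  For $E\in\M_j$, put
$\bar s(E)=\iota_f(s_j(E))\in\det R\Gamma(E|_C)^{-1}$.  By
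\eqref{eq:hecke-curve}, we have $\bar s(E)=\bar s(E')$ for every modification
$E\subset E'$ in $\mathfrak H_j$ at a point outside $C$.

If $Z$ is disjoint from $C$, then $E_{Z,e}|_C$ is an extension of two fixed
line bundles.  Its determinant of cohomology is therefore a fixed line, which
we trivialize.  We obtain a regular function $\varphi_Z(e)=\bar s(E_{Z,e})$
on the open subset of $\D(Z)$ where $E_{Z,e}$ is slope-semistable.

\begin{lemma}\label{lem:constant}
If $Z$ is large, then $\varphi_Z$ is constant on the fibres of $\rho$.
\end{lemma}

\begin{proof}
The domain of $\varphi_Z$ meets each fibre in an open subset of an affine
space, and $\D^\times(Z)$ is dense in $\D(Z)$.  It therefore suffices to show
that the differential of $\varphi_Z$ at each $e\in\D^\times(Z)$ vanishes on
$\ker\rho$.

The restriction $H^0(P)\to H^0(P|_Z)$ is injective.  Choose a right inverse
$\tau$ of its transpose.  For $x\in S$ and $\eta\in P_x^\vee$, put
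\[
 \bar\eta=\eta-\tau(\eta|_{H^0(P)}).
\]
This functional annihilates $H^0(P)$.  The blow-up $\widetilde S$ of $S$
along $Z$ parametrizes the subschemes $Z^+\supset Z$ with
$I_Z/I_{Z^+}\cong\Ocal_x$, where $x$ is the image point in $S$.  Let $T$ be
the total space of the pullback of $P^\vee$ to $\widetilde S$.  The groups
$\Hom$ and $\Ext^2$ from $I_{Z^+}\otimes A\otimes\Lambda$ to $A^{-1}$ vanish.
Hence the spaces $\D(Z^+)$ form a vector bundle on $\widetilde S$ which
carries a universal extension, and the sheaves
\[
 E_{Z^+,\,e+\bar\eta},\qquad(Z^+,\eta)\in T,
\]
form a flat family.  Here $x$ is allowed to lie on $C$.  For $\eta=0$ these
are subsheaves of colength one in the stable bundle $E_{Z,e}$.  The family is
thus slope-stable on an open neighbourhood $T'$ of the zero section.

As in \eqref{eq:hecke}, additivity of determinants identifies the pullback of
$\mu(L)$ to $T'$ with the pullback of $L$.  Our sequence gives a section $u$
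of this line bundle, and
\[
 u(Z^+,\eta)=f(x)\,\varphi_{Z^+}(e+\bar\eta)\qquad\text{for }x\notin C.
\]
The term of $u$ which is linear in $\eta$ is a section
\[
 \phi\in H^0(\widetilde S,P\otimes L)=H^0(S,P\otimes L).
\]

Now take $x=z\in Z$.  For small $\eta$, the class $e+\bar\eta$ lies in
$\D^\times(Z)$, and $E_{Z^+,e+\bar\eta}$ is a modification of the bundle
$E_{Z,e+\bar\eta}$ at $z\notin C$.  Hence
$\varphi_{Z^+}(e+\bar\eta)=\varphi_Z(e+\bar\eta)$.  Comparing linear terms
gives
\[
 (d\varphi_Z)_e(\bar\eta)=\eta(\phi/f),\qquad z\in Z,\ \eta\in P_z^\vee.
\]
Every $e'\in\D(Z)$ equals $\sum_z\overline{e'_z}$, because it annihilates
$H^0(P)$.  Summing over $z$ and using \eqref{eq:rho}, we obtain
$(d\varphi_Z)_e(e')=\rho(e')(\phi)$.  This vanishes on $\ker\rho$.
\end{proof}

\begin{proposition}\label{prop:rank}
The free module $\Hmod$ has rank at most $2^g$.
\end{proposition}

\begin{proof}
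Let $E_1$ and $E_2$ be slope-semistable bundles with determinant $\Lambda$,
and fix an isomorphism $E_1|_C\cong E_2|_C$ compatible with the determinants.
We claim that it carries $\bar s(E_1)$ to $\bar s(E_2)$.  Choose $A$ so that
both $E_i\otimes A(-C)$ are globally generated and have no first cohomology.
A nowhere vanishing section of $E_1\otimes A|_C$ then lifts to both
$E_i\otimes A$.  By Bertini's theorem, general lifts have reduced finite zero
schemes $Z_i$, disjoint from $C$.  Thus $E_i\cong E_{Z_i,e_i}$, and the given
isomorphism identifies the restricted extensions.  In particular,
$\rho(e_1)=\rho(e_2)$.  For a large set $Z\supset Z_1\cup Z_2$,
Lemma~\ref{lem:constant} gives
\[
 \varphi_{Z_1}(e_1)=\varphi_Z(e_1)=\varphi_Z(e_2)=\varphi_{Z_2}(e_2).
\]
The outer equalities come from modifications at the points of
$Z\setminus Z_i$.  This proves the claim.

Let $\Bun_C$ be the stack of rank-two bundles $E_C$ on $C$ with determinant
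$\Lambda|_C$.  The target of $\rho$ parametrizes such bundles together with a
nowhere vanishing section of $E_C\otimes A$.  It is smooth over $\Bun_C$
where $H^1(E_C\otimes A)=0$.  By Lemma~\ref{lem:extension}, open subsets of
the spaces $\D^\times(Z)$ form a smooth cover of $\Bun_C$ as $A$ and $Z$
vary.  By the claim, the sections $\bar s$ on this cover agree at every
closed point of its fibre products, which are reduced.  They descend to a
section of the determinant line bundle on $\Bun_C$.

This section determines $s_j$ at every locally free sheaf, again by the
claim.  Since such sheaves are dense in $\M_j$, it determines $s$.  The line
bundle $\Lambda|_C$ has even degree, so $\Bun_C$ is isomorphic to the stack
of $\mathrm{SL}_2$-bundles.  The determinant line bundle on that stack has a
$2^g$-dimensional space of sections \cite{Beauville,BeauvilleLaszlo}.  The
solutions of \eqref{eq:eigen} therefore form a space of dimension at most
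$2^g$.
\end{proof}

\section{Extension from the one-nodal locus}\label{sec:splitting}

\subsection{The Wirtinger pairing}

Let $C\in B^\circ$, and let $\overline J$ be its compactified Jacobian of
sheaves with Euler characteristic zero.  For $M\in\Pic^0(C)$, let
$\Theta_M\subset\overline J$ be the divisor defined by
$H^0(F\otimes M)\ne0$.

\begin{lemma}\label{lem:wirtinger}
The sections of $\Theta^2$ on $\overline J$ with divisors
$\Theta_M+\Theta_{M^{-1}}$, for $M\in\Pic^0(C)$, span a space of dimension
$2^g$.
\end{lemma}

\begin{proof}
For a smooth curve this is the classical addition formula
\[
 \vartheta(x+y)\vartheta(x-y)=\sum_\epsilon\vartheta_\epsilon(x)
 \vartheta_\epsilon(y),
\]
in which the $\vartheta_\epsilon$ form a basis of the second-order theta
functions.

Suppose that $C$ has a node, and let $\vartheta$ and $\vartheta_\epsilon$ now
refer to its normalization, of genus $g-1$.  The normalization of
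$\overline J$ is a $\Pp^1$-bundle over the Jacobian of that curve.  In
analytic coordinates $(x,X)$, with $X$ the fibre coordinate, an element
$(y,Y)$ of $\Pic^0(C)$ acts by $(x,X)\mapsto(x+y,XY)$.  The theta divisor has
equation
\[
 \theta(x,X)=\vartheta(x+a)+X\vartheta(x-a)
\]
for a constant vector $a$ \cite[Chapter~III]{Fay}.  Up to scalars, the
sections in question pull back to the products
$\theta(x+y,XY)\theta(x-y,XY^{-1})$.  By the addition formula, such a product
equals
\[
 \sum_\epsilon\bigl(\vartheta_\epsilon(x+a)+X^2\vartheta_\epsilon(x-a)\bigr)
 \vartheta_\epsilon(y)
 +\sum_\epsilon X\vartheta_\epsilon(x)
 \bigl(Y\vartheta_\epsilon(y-a)+Y^{-1}\vartheta_\epsilon(y+a)\bigr).
\]
The $2\cdot2^{g-1}$ functions of $(x,X)$ in this expression are linearly
independent, and so are the functions of $(y,Y)$.
\end{proof}

\subsection{The splitting theorem}

\begin{theorem}\label{thm:splitting}
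The homomorphism $\SD$ is an isomorphism, and
$\pi_*\Theta_\Lambda\cong\bigoplus_j\Ocal_B(-j)^{\oplus a_j}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:free} and Proposition~\ref{prop:rank}, the sheaf
associated with $\Hmod$ is
$\mathcal H=\bigoplus_j\Ocal_B(-j)^{\oplus a_j}$, of rank at most $2^g$.
Lemma~\ref{lem:linear} gives a morphism $\mathcal H\to\pi_*\Theta_\Lambda$.

Let $C\in B^\circ$, and choose a square root $\kappa$ of $\Lambda|_C$.
Tensoring by $\kappa$ identifies $\pi^{-1}(C)$ with $\overline J$.  The image
of the composite
\[
 \mathcal H|_{[C]}\longrightarrow(\pi_*\Theta_\Lambda)|_{[C]}
 \longrightarrow H^0(\overline J,\Theta_\Lambda)
\]
contains $\sigma_j(E,\,\cdot\,)$ for every $j$ and every $E\in\M_j$.  By
Lemma~\ref{lem:extension}, for any $M\in\Pic^0(C)$ we can choose $E$ with
$E|_C\cong\kappa\otimes(M\oplus M^{-1})$.  The section
$\sigma_j(E,\,\cdot\,)$ then has divisor $\Theta_M+\Theta_{M^{-1}}$.
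Lemma~\ref{lem:wirtinger} shows that the composite has rank at least $2^g$.
Hence $\mathcal H$ has rank $2^g$, and the morphism is injective on every
fibre over $B^\circ$.

By Lemma~\ref{lem:one-dimensional}, $\pi_*\Theta_\Lambda$ is torsion-free of
rank $2^g$, so it is locally free outside codimension two.  The morphism is
therefore an isomorphism outside codimension two.  Since $\mathcal H$ is
locally free, the composite of the injections
\[
 \mathcal H\longrightarrow\pi_*\Theta_\Lambda\longrightarrow
 (\pi_*\Theta_\Lambda)^{\vee\vee}
\]
is an isomorphism, and so is each of them.  The module $\Hmod$ is free, so it
is recovered from the global sections of the twists of $\mathcal H$.  Thus
$\SD$ is an isomorphism.
\end{proof}

For an ample class $\omega$ lying on no wall, let $M_\omega(j)$ be the moduli
space of $\omega$-semistable rank-two sheaves with $c_1=0$ and $c_2=j$.

\begin{corollary}[The Donaldson series]\label{cor:donaldson}
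In type~\textnormal{(a)}, the series $\sum_j\chi(M_\omega(j),\mu(L))t^j$
agrees with $(1-t)^{-\chi(L)}\sum_ja_jt^j$ in all sufficiently large degrees.
\end{corollary}

\begin{proof}
A sheaf which is slope-semistable for one of $\omega$ and $-K$, but is not
slope-stable for both, has the form \eqref{eq:wall} with $\xi$ orthogonal to
a class on the segment joining them.  By the Hodge index theorem and
compactness of the segment, $\xi^2+\xi\cdot K$ is bounded above for such
$\xi$.  By \eqref{eq:wall-dimension}, the two smooth moduli stacks agree
outside codimension two when $j\gg0$.  Hence
$V_j=H^0(M_\omega(j),\mu(L))$.  The higher cohomology of $\mu(L)$ on
$M_\omega(j)$ vanishes for $j\gg0$ \cite[Proposition~2.9]{Goettsche}.  Now
apply \eqref{eq:hilbert-series}.
\end{proof}

\section{Plane curves}\label{sec:plane}

Let $S=\Pp^2$ and $L=dH$, with $d\ge3$.

\subsection{The splitting type}

\begin{corollary}\label{cor:plane-type}
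For $\Lambda=\Ocal$, one has $a_j=p_{d,j}$ for every $j$.
\end{corollary}

\begin{proof}
By \eqref{eq:hilbert-series}, we must compare $\dim V_j$ with the
coefficients of the series defining $p_d$.  The proof of
Theorem~\ref{thm:free} gives $V_0=\C$ and $V_1=W$.

For $j\ge2$, the twisted moduli space $M_j$ is $M(0,j)$, and $V_j$ embeds in
$H^0(M(0,j),\mu(dH))$.  For $j\ge3$ this embedding is an isomorphism by
Lemma~\ref{lem:strata}(ii).  There is no higher cohomology, since $M_j$ has
canonical singularities and $\mu(dH)-K_{M_j}=\mu((d+6)H)$ is nef and big.

For $j=2$, the conic of jumping lines identifies $(M(0,2),\mu(H))$ with
$(\Pp^5,\Ocal(1))$ \cite{Barth}.  The sections of $\Ocal(1)$ are spanned by
the canonical sections of $\lambda(\Ocal_\ell(-1))$ for lines $\ell$, which
are defined on all of $\M_2$.  Hence $V_2=H^0(\Pp^5,\Ocal(d))$.
\end{proof}

\subsection{Duality}

\begin{proposition}\label{prop:duality}
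Put $\Lambda=\Ocal$ for odd $d$ and $\Lambda=\Ocal(1)$ for even $d$, and put
$c=\lfloor d^2/4\rfloor$.  Then
$(\pi_*\Theta^2)^\vee\cong(\pi_*\Theta_\Lambda)(c)$.
\end{proposition}

\begin{proof}
We work on the universal curve over $B^\circ$.  For a family $M$ of line
bundles, write $\lambda(M)=\det R\Gamma(M)^{-1}$, and put $h=\Ocal_B(1)$.
Bimultiplicativity of the Deligne pairing \cite{Deligne} gives
\begin{equation}\label{eq:deligne}
 \lambda(F\otimes M)\otimes\lambda(F\otimes M^{-1})
 \cong\lambda(F)^2\otimes\Xi,\qquad
 \Xi=\lambda(M)\otimes\lambda(M^{-1})\otimes\lambda(\Ocal_C)^{-2}.
\end{equation}
Here $\Xi$ descends to the relative Picard scheme $\Pic^0$.

Write $d-3=a+b$ with $a-b\in\{0,1\}$.  The map $M\mapsto M(b)$ embeds
$\Pic^0$ in the moduli space attached to $\Lambda$, with complement of
codimension at least two.  Under this embedding, $\Theta_\Lambda$ restricts
to $\lambda(M(a))\otimes\lambda(M(b))$.  The relative dualizing sheaf is
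$\Ocal_C(d-3)\otimes h$.  Serre duality and the equation of the universal
curve give
\[
 \lambda(M(b))\cong\lambda(M^{-1}(a))\otimes
 h^{\binom{b+2}2-\binom{a+2}2},\qquad
 \lambda(\Ocal_C(a))\cong h^{-\binom{b+2}2}.
\]
Apply \eqref{eq:deligne} with $F=\Ocal_C(a)$.  Since
$\binom{a+2}2+\binom{b+2}2=c$, we obtain $\Xi\cong\Theta_\Lambda(c)$.

Now let $F$ vary in the relative Picard scheme $\Pic^{g-1}$.  The product of
the canonical sections on the left of \eqref{eq:deligne} is a section of
$\Theta^2\boxtimes\Xi$ on $\Pic^{g-1}\times_{B^\circ}\Pic^0$.  By normality of
the two moduli spaces and flat base change, it is a section of
\[
 \pi_*\Theta^2\otimes(\pi_*\Theta_\Lambda)(c)
\]
over $B^\circ$.  By Lemma~\ref{lem:wirtinger}, this tensor has rank $2^g$ at
every point.  It gives the required isomorphism over $B^\circ$, and this
extends to $B$ because both sides are locally free.
\end{proof}

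\subsection{Higher levels}

\begin{proposition}\label{prop:large-level}
Let $d\ge6$ and $\Lambda=\Ocal$.  There are integers $k$ and $i$, with
$0<i<\dim B$, such that $H^i(B,(\pi_*\Theta^r)(k))\ne0$ for all $r\gg0$.
\end{proposition}

\begin{proof}
Let $X_d$ be the moduli space of semistable $d\times d$ matrices of linear
forms $x_0A_0+x_1A_1+x_2A_2$ under left and right multiplication.  It is a
projective Cohen--Macaulay variety of dimension $d^2+1$.  The coefficients of
the determinant are sections of an ample line bundle $\Ocal(1)$.  Let $Z$ be
their common zero locus, and let $e$ be its codimension.

The sheaves in $U=N\setminus\Theta$ are exactly the cokernels of injective
maps $\Ocal(-2)^{\oplus d}\to\Ocal(-1)^{\oplus d}$, and this resolution is
functorial; see \cite{BeauvilleDet}.  Hence $U\cong X_d\setminus Z$, and
$\pi^*\Ocal_B(1)$ corresponds to $\Ocal(1)$.

The polynomials $\det A_0$ and $\det A_1$ have no common factor, so $e\ge2$.
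The general skew-symmetric $3\times3$ matrix of linear forms is stable and
has determinant zero.  Direct sum with it maps $X_{d-3}$ injectively to $Z$,
so $e\le6d-9$.  Put $i=e-1$.  For $d\ge6$,
\[
 0<i\le6d-10<\frac{d(d+3)}2=\dFor $k\gg0$, the line bundle $\Ocal(k)$ has no higher cohomology on $X_d$.
Since $X_d$ is Cohen--Macaulay,
\[
 H^i(U,\Ocal(k))\cong H^e_Z(X_d,\Ocal(k))
 \cong H^0\bigl(X_d,\mathcal H^e_Z(\Ocal)\otimes\Ocal(k)\bigr).
\]
The last group is nonzero for $k\gg0$, because $\mathcal H^e_Z(\Ocal)$
contains a nonzero coherent subsheaf.  Fix such a $k$.  Since $\Theta$ is an
effective $\pi$-ample Cartier divisor,
\[
 H^i(U,\Ocal(k))=\varinjlim_rH^i(N,\Theta^r(k))
 =\varinjlim_rH^i\bigl(B,(\pi_*\Theta^r)(k)\bigr).
\]
A nonzero element of this limit is represented in every sufficiently late
term.
\end{proof}

\end{document}
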